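\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\pd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\hS}{\widehat S}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Time-dependent wave speeds from a small part of the boundary]{Recovery of time-dependent wave speeds, damping coefficients and potentials from an arbitrarily small part of the boundary}
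\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\rho(t,x)\pd_t^2u-\Delta_gu+a(t,x)\pd_tu+q(t,x)u=0$, with smooth coefficients, on a compact manifold of dimension $n\geq2$ with strictly convex boundary. Waves are emitted from an arbitrary open piece of the boundary and are reflected everywhere else. We prove that their final states determine $\rho$, $a$ and $q$ in the whole region that they reach, provided that the coefficients are known near the final time and that, near each boundary point, at most one of the three is unknown. As a consequence, a time-dependent wave speed that is known and stationary at early times, or at late times, is determined by the Dirichlet-to-Neumann map between two arbitrarily small, possibly disjoint, pieces of the boundary. No analyticity or smallness is assumed, and caustics and trapped rays are allowed. The main tool is an energy estimate, with a Lorentz boost as multiplier, in the wedge between an incident front and its reflection.
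\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
Let $(M,g)$ be a smooth compact connected Riemannian manifold of dimension $n\geq2$ with nonempty boundary, for instance the closure of a smooth bounded domain of $\R^n$. Put $Q=[0,T]\times M$ and $\Sigma=[0,T]\times\pd M$, and let $\nu$ be the outward unit normal. Given real functions $\rho,a,q\in C^\infty(Q)$ with $\rho>0$, we set
\[
L=\rho\,\pd_t^2-\Delta_g+a\,\pd_t+q .
\]
The wave speed is $\rho^{-1/2}$. Let $\Gamma,\Gamma'$ be nonempty open subsets of $\pd M$. For $f\in C_0^\infty((0,T)\times\Gamma)$, let $u$ solve
\begin{equation}\label{ibvp}
Lu=0\ \text{ in }Q,\qquad u_{|\Sigma}=f,\qquad u_{|t=0}=\pd_tu_{|t=0}=0 .
\end{equation}
We use two kinds of data, the final state and the local Dirichlet-to-Neumann map:
\[
\cF f=(u_{|t=T},\pd_tu_{|t=T}),\qquad \Lambda f=\pd_\nu u_{|(0,T)\times\Gamma'} .
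\]

A \emph{causal curve} is a Lipschitz curve $t\mapsto(t,x(t))$ in $Q$, possibly reduced to a point, such that $\rho|\dot x|_g^2\leq1$. Let $\cD_\Gamma$ be the set of points reached by causal curves that start on $(0,T)\times\Gamma$. The solution of \eqref{ibvp} is supported in $\cD_\Gamma$, so the data say nothing about the coefficients away from this set. We ask whether they determine $\rho$, $a$ and $q$ in all of $\cD_\Gamma$, however small $\Gamma$ is.

\subsection{Physical and mathematical motivations}
The functions $\rho$ and $a$ describe the density and the absorption of a medium that changes while it is probed. Sources and receivers usually cover a small part of the surface, and the rest of the surface acts as a mirror.

For stationary media, small sets of measurements are handled by the boundary control method \cite{Be,KKL}. That method rests on Tataru's unique continuation theorem \cite{Ta}, which fails for coefficients that are only smooth in time \cite{AB}. For such coefficients one cannot use this theorem to transfer data from a small piece of the boundary to the rest. The problem is also a hyperbolic counterpart of the Calder\'on problem with partial data; see \cite{KSU} and the recent preprint \cite{OA}.

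\subsection{State of the art}
The starting point of this work is a theorem of Kian \cite{Ki}. For $\rho=1$ and a Euclidean domain, he recovered a time-dependent damping coefficient, known on $\pd Q$, together with a time-dependent potential. His data consist of all initial and Dirichlet inputs, the Neumann trace on roughly half of the boundary, and $u_{|t=T}$. Results of this type on manifolds, under hypotheses that make a ray transform injective, are in \cite{KO,FIKO,LSY}. In these works the wave speed is known and stationary.

Eskin \cite{E1,E2} treated data on a part of the boundary, including the recovery of the principal part, for coefficients that are analytic in time.

Without analyticity, the general results use the whole boundary. Potentials have been recovered near the Minkowski geometry by Alexakis, Feizmohammadi and Oksanen \cite{AFO}, and under a foliation by smooth light cones by Filippas and Oksanen \cite{FO}. Krishnan, Rakesh and Senapati \cite{KRS1,KRS2} recovered lower order coefficients in the whole space from the final states of delayed plane or spherical waves. For the principal part, Oksanen, Rakesh and Salo \cite{ORS1,ORS2} proved uniqueness from the full Cauchy data when one of the two Lorentzian metrics is close to the Minkowski metric. A class of metrics with a product structure is treated in \cite{CJLT}.

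We know of no earlier result that determines a general smooth time-dependent wave speed from partial boundary data.

\subsection{Main result}
Let $L_1,L_2$ be two operators as above, with coefficients $(\rho_j,a_j,q_j)$ and data $\cF_j,\Lambda_j$. The set $\cD_\Gamma$ is defined with $\rho_1$. We use two hypotheses.
\begin{enumerate}
\item[(H1)] For each $t\in[0,T]$, the boundary $\pd M$ is strictly convex for the metric $\rho_1(t,\cdot)g$.
\item[(H2)] Each point of $\Sigma$ has a neighborhood in $Q$ where at least two of the functions $\rho_1-\rho_2$, $a_1-a_2$, $q_1-q_2$ vanish identically.
\end{enumerate}
Condition (H2) is automatic when only one coefficient is unknown. It imposes nothing away from the boundary.

\begin{Thm}\label{t1}
Assume {\rm(H1)}, {\rm(H2)}, and that $L_1=L_2$ near $\{t=T\}$. Let $\Gamma\subset\pd M$ be any nonempty open set. Then $\cF_1=\cF_2$ if and only if
\begin{equation}\label{concl}
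\rho_1=\rho_2,\qquad a_1=a_2,\qquad q_1=q_2\qquad\text{in }\cD_\Gamma .
\end{equation}
\end{Thm}

The second theorem uses lateral measurements only. The sets $\Gamma$ and $\Gamma'$ are arbitrary and may be disjoint.

\begin{Thm}\label{t2}
Assume {\rm(H1)} and $\Lambda_1=\Lambda_2$.
\begin{enumerate}
\item[(i)] Suppose that {\rm(H2)} holds and that the coefficients of $L_1$ and $L_2$ are equal and independent of $t$ on $[T-T_0,T]$. Let $d_0$ be the distance of the metric $\rho_1(T,\cdot)g$. If $T_0>2\max_{x\in M}d_0(x,\Gamma')$, then \eqref{concl} holds.
\item[(ii)] Suppose that $a_j=q_j=0$ and that $\rho_1,\rho_2$ are equal and independent of $t$ on $[0,T_0]$. Let $d_0$ be the distance of the metric $\rho_1(0,\cdot)g$. If $T_0>2\max_{x\in M}d_0(x,\Gamma)$, then $\rho_1=\rho_2$ at every point from which a causal curve reaches $(0,T)\times\Gamma'$.
\end{enumerate}
\end{Thm}

In particular, a wave speed that starts from a known stationary state and then varies smoothly in space and time is determined from an arbitrarily small piece of a strictly convex boundary. After the initial period nothing is known about it, not even on the boundary. The region of uniqueness is the largest one allowed by causality. The speeds need not be close to each other or to a constant, and nothing is assumed about conjugate points or trapping.

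Let us also say what is not proved. Unlike \cite{Ki}, we need smooth coefficients and a convex boundary. The metric $g$ is known. We have not been able to remove (H2), that is, to separate two unknown coefficients at the same point of the reflecting boundary.

The proof examines the last front from $\Gamma$ that still meets the set where $L_1\neq L_2$, and shows that $L_1=L_2$ near the point of contact. When this point is interior, we adapt a known method. One sends a family of delayed waves, bounds the trace of their difference on the front by a backward energy estimate, and integrates over the delay. This method is due to \cite{KRS1,KRS2} and goes back to \cite{BK,RS}. From \cite{ORS2} we take the use of temporal weights and the comparison of the smooth parts of two waves whose fronts differ.

The method breaks down when the contact point is on the reflecting boundary. The reflected front then contributes a term of exactly the same size as the one to be estimated. Theorem \ref{wedge} shows that, with a suitable weight, the incident term is bounded by the reflected one with constant exactly one. An interior point is crossed by the incident front strictly before it is crossed by the reflected front. A first moment in the delay therefore turns this bound into a coercive estimate. The terms caused by the mismatch of the fronts are quadratic, and we absorb them by interpolation, in the spirit of \cite{SU}.

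\subsection{Outline}
Section 2 fixes the notation and describes the causal past of the set where the operators differ. Section 3 contains the two energy estimates. In Section 4 we select the contact point, and in Section 5 we construct the waves that probe it. Theorems \ref{t1} and \ref{t2} are proved in Section 6.

\section{Preliminary results}

We extend $g$ and the coefficients smoothly across $\pd M$. For covectors $\xi=(\xi_t,\xi_x)$ and $\zeta$ we write
\[
\ip\xi\zeta=\rho\,\xi_t\zeta_t-g(\xi_x,\zeta_x),\qquad \xi^\sharp=(\rho\,\xi_t,-\xi_x),\qquad Du=(du)^\sharp,\qquad \Box u=\dv Du ,
\]
where the divergence is taken with respect to $dt\,dV_g$. The form $\ip\cdot\cdot$ is dual to the Lorentzian metric $\rho^{-1}dt^2-g$, whose null geodesics we call \emph{rays}. When two operators are present, this notation refers to $L_1$.

Let $x_n$ be the signed distance to $\pd M$, positive in the interior. Condition (H1) means that $\ddot x_n<0$ along a ray at every point near $\Sigma$ where $\dot x_n=0$. Hence a ray tangent to $\Sigma$ lies outside $Q$ on both sides of the point of tangency. Also, a short ray with both ends in $Q$ lies in $Q\setminus\Sigma$, except possibly for its ends.

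A \emph{phase} is a smooth function $\phi$ with $\ip{d\phi}{d\phi}=0$ and $\pd_t\phi>0$. It is nondecreasing along causal curves. The vector field $Z_\phi=D\phi$ is tangent to the level sets of $\phi$, and its integral curves are rays. With $\cT_\phi=2Z_\phi+(L-q)\phi$ we have
\begin{equation}\label{prod}
L\big(A\,F(\phi)\big)=F(\phi)\,LA+F'(\phi)\,\cT_\phi A .
\end{equation}
We put $\pi_\phi\xi=\xi-(\xi_t/\pd_t\phi)\,d\phi$. This covector has no $dt$ component, and $|\pi_\phi dw|$ measures the derivatives of $w$ along the level sets of $\phi$. Integrals over $\{\phi=\tau\}$ are taken with respect to $\delta(\phi-\tau)\,dt\,dV_g$, so that a further integration in $\tau$ gives $dt\,dV_g$.

We use the classical theory of the mixed problem, see \cite{LLT} and \cite[Section 24.1]{Ho}. If $f\in H^1(\Sigma)$ vanishes near $t=0$, then \eqref{ibvp} has a unique solution in the energy space, which depends continuously on $f$. Smooth data vanishing near $t=0$ give smooth solutions. A solution with zero initial data is supported in the causal future of the supports of its boundary and interior sources. The same statements hold backward in time.

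From now until Section 6.3 we assume the hypotheses of Theorem \ref{t1} and $\cF_1=\cF_2$. Let
\[
S=\operatorname{supp}(\rho_1-\rho_2,\ a_1-a_2,\ q_1-q_2)\subset Q ,
\]
and let $\hS$ be the set of points from which a causal curve reaches $S$. A curve can be stopped at its first point in $S$, so $\hS$ is the same for $\rho_1$ and for $\rho_2$. It is compact, by the Arzel\`a--Ascoli theorem, and it does not meet $\{t=T\}$. Put
\[
m(x)=\max\big(\{0\}\cup\{t:\ (t,x)\in\hS\}\big).
\]
Since the speed is bounded below, $m$ is Lipschitz. Moreover $\hS\cap\{t>0\}=\{0<t\leq m(x)\}$. In particular the coefficients of $L_1$ and $L_2$ agree to infinite order on the graph $\{t=m(x)>0\}$.

\begin{lem}\label{l1}
{\rm(a)} Let $f\in H^1(\Sigma)$ have compact support in $(0,T)\times\Gamma$. Then the corresponding solutions $u_1,u_2$ of \eqref{ibvp} agree outside $\hS$.

{\rm(b)} Consider a curve, causal for $\rho_1$ or for $\rho_2$, that starts in $\{t\geq m(x),\ t>0\}$ and ends in $\hS$. It lies on the graph of $m$. Unless it is a point, it is a ray of both metrics, and it can meet $\Sigma$ only at its ends, transversally.
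\end{lem}

\begin{proof}
(a) For smooth $f$, the function $w=u_1-u_2$ vanishes on $\Sigma$ and has zero Cauchy data at $t=T$. The function $L_1w=(L_2-L_1)u_2$ is supported in $S$. Hence $w$ is supported in $\hS$. The general case follows by density.

(b) The curve lies in $\hS$ because its end does. Now follow the same spatial path, at the same fraction of the local speed, starting slightly later. The new curve starts outside $\hS$, so it stays outside. Letting the delay tend to zero shows that the original curve lies in $\{t\geq m(x)\}$. Thus it lies on the graph, and it is causal for both speeds.

Let $p_-$ and $p_+$ be nearby points of the curve, $p_-$ being the earlier one. In the extended manifold, the earliest causal curve from $p_-$ to the vertical line through $p_+$ is a short ray, and it is unique. By (H1) this ray lies in $Q$ and meets $\Sigma$ at most at its ends. It cannot arrive before $p_+$, since it stays in $\{t\geq m(x)\}$ by the first paragraph. So it coincides with our curve between $p_-$ and $p_+$. Transversality follows from (H1).
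\end{proof}

\section{Energy estimates}

In this section $N$ is a relatively open subset of $Q$ with $\overline N\subset\{0<t<T\}$, and all phases, weights and amplitudes are smooth near $\overline N$. We call a function \emph{admissible} on a subset of $N$ if it is real, smooth up to the boundary of that subset, and zero outside a compact subset of $N$. The first estimate is of the kind used in \cite{KRS1,ORS2}.

\begin{prop}\label{one}
Let $\phi$ be a phase and let $\theta$ satisfy $\sqrt\rho\,\pd_t\theta>|\nabla\theta|$. Let $P$ be an operator with smooth coefficients and the same principal part as $L$. There are $C,\sigma_0>0$ with the following property. Let $\tau,\theta_0\in\R$, and let $w$ be admissible on $\Omega=N\cap\{\phi\geq\tau,\ \theta\geq\theta_0\}$ and vanish on $\Sigma$. Then, for $\sigma\geq\sigma_0$,
\[
\int_{\Omega\cap\{\phi=\tau\}}e^{\sigma\theta}\big(|\pi_\phi dw|^2+w^2\big)\leq\frac C\sigma\int_\Omega e^{\sigma\theta}|Pw|^2 .
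\]
\end{prop}

\begin{proof}
Consider the vector field $K=(\rho w_t^2+|\nabla w|^2+w^2,\,-2w_t\nabla w)$. It has no flux through $\Sigma$, and for some $c_0>0$,
\[
\dv K=2w_tPw+O(|dw|^2+w^2),\qquad K\theta\geq c_0(|dw|^2+w^2),\qquad K\phi=\pd_t\phi\,\big(|\pi_\phi dw|^2+w^2\big).
\]
Apply the divergence theorem to $e^{\sigma\theta}K$ on $\Omega$ and drop the nonnegative term on $\{\theta=\theta_0\}$. This gives
\[
\int_{\Omega\cap\{\phi=\tau\}}e^{\sigma\theta}K\phi+\int_\Omega e^{\sigma\theta}(\sigma K\theta+\dv K)\leq0 .
\]
For large $\sigma$ the claim follows from $2|w_tPw|\leq\frac12c_0\sigma w_t^2+\frac2{c_0\sigma}|Pw|^2$.
\end{proof}

Now let $\phi$ be an incident phase and $\psi$ its reflection. Precisely, we assume that $\kappa=\ip{d\phi}{d\psi}>0$, and that
\[
r=\phi-\psi
\]
is positive in $N\setminus\Sigma$ and vanishes on $\Sigma$, with $dr\neq0$. We also assume that there are positive functions $A,B$ with
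\begin{equation}\label{AB}
\cT_\phi A=0,\qquad \cT_\psi B=0,\qquad A=B\ \text{ on }\Sigma .
\end{equation}

\begin{Thm}\label{wedge}
There are $C,\sigma>0$ with the following property. Let $\tau>\tau_0$, and let $w$ be admissible on the wedge $\Omega=N\cap\{\tau_0\leq\psi\leq\tau\leq\phi\}$. Then
\begin{equation}\label{wedgeest}
\int_{\Omega\cap\{\phi=\tau\}}e^{\sigma t}\,r\,|\cT_\phi w|^2\leq\int_{\Omega\cap\{\psi=\tau\}}e^{\sigma t}\,r\,|\cT_\psi w|^2+C\int_\Omega r\,|Lw|^2 .
\end{equation}
\end{Thm}

It is essential that the first term on the right has coefficient one. In a flat half-space with $\phi=t+x_n$ and $\psi=t-x_n$, the multiplier used below is, up to a constant factor, the Lorentz boost $x_n\pd_t+(t-\tau)\pd_{x_n}$.

\begin{proof}
\emph{Step 1: the current of one phase.} For a covector $\xi$ put
\[
J_\phi[\xi]=2\ip\xi{d\phi}\,\xi^\sharp-\ip\xi\xi\,Z_\phi .
\]
Since $d\phi$ is null, $J_\phi[\xi]$ does not change when a multiple of $d\phi$ is added to $\xi$. Thus it is a quadratic expression in $\pi_\phi\xi$, and
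\begin{equation}\label{flux}
J_\phi[\xi]\,t=\rho\,\pd_t\phi\,|\pi_\phi\xi|^2,\qquad J_\phi[\xi]\,\phi=2\ip\xi{d\phi}^2 .
\end{equation}
For any function $v$, the product rule gives
\begin{equation}\label{divJ}
\dv J_\phi[dv]=2(Z_\phi v)\,\Box v+2\operatorname{Hess}\phi\,(Dv,Dv)-\ip{dv}{dv}\,\Box\phi ,
\end{equation}
where the Hessian is that of the Lorentzian metric.

Take $v=w/A$ and write $dv=\lambda\,d\phi+\eta$ with $\eta=\pi_\phi dv$. We have $A^{-1}Lw=\Box v+Xv+O(|v|)$ for a smooth vector field $X$, and the equation $\cT_\phi A=0$ says that $X\phi=-\Box\phi$. Hence
\[
\Box v=A^{-1}Lw+\lambda\,\Box\phi+O(|\eta|+|v|),\qquad \ip{dv}{dv}=2\lambda\,Z_\phi v-|\eta|^2,\qquad Z_\phi v=O(|\eta|).
\]
The eikonal equation gives $\operatorname{Hess}\phi\,(Z_\phi,\cdot)=0$, so the Hessian term in \eqref{divJ} is $O(|\eta|^2)$. The two terms of \eqref{divJ} that contain $\lambda$ cancel. Therefore
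\[
|\dv J_\phi[dv]|\leq C\big(|\eta|^2+v^2+|Lw|^2\big).
\]

Now define
\[
\xi=A\,dv=dw-w\,d\log A,\qquad K_\phi=J_\phi[\xi]+w^2Z_\phi,\qquad e_\phi=|\pi_\phi\xi|^2+w^2 .
\]
Note that $J_\phi[\xi]=A^2J_\phi[dv]$, that $\ip\xi{d\phi}=\frac12\cT_\phi w$, and that $\dv(w^2Z_\phi)=O(e_\phi)$. With \eqref{flux} we obtain
\begin{equation}\label{Kphi}
K_\phi t\geq c_0\,e_\phi,\qquad K_\phi\phi=\tfrac12|\cT_\phi w|^2,\qquad |\dv K_\phi|\leq C\big(e_\phi+|Lw|^2\big).
\end{equation}
Define $\xi'=dw-w\,d\log B$, $K_\psi$ and $e_\psi$ in the same way from $\psi$ and $B$. They satisfy the analogue of \eqref{Kphi}.

\emph{Step 2: the cross terms.} We have $K_\phi\psi=G(\xi)+\kappa w^2$ and $K_\psi\phi=G(\xi')+\kappa w^2$, where
\[
G(\xi)=2\ip\xi{d\phi}\ip\xi{d\psi}-\kappa\ip\xi\xi .
\]
The form $G$ does not change when multiples of $d\phi$ and $d\psi$ are added to $\xi$. It is nonnegative on their orthogonal complement, hence everywhere. By \eqref{AB}, $\log(A/B)=r\,b$ with $b$ smooth. Thus
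\[
\xi'-\xi=wb\,(d\phi-d\psi)+rw\,db .
\]
Consequently $G(\xi')=G(\pi_\phi\xi+rw\,db)$ and $G(\xi)=G(\pi_\phi\xi)$, so that $|G(\xi')-G(\xi)|\leq Cr\,e_\phi$. By symmetry the same bound holds with $e_\psi$. In $\Omega$, $r$ is the sum of the nonnegative numbers $\tau-\psi$ and $\phi-\tau$. Therefore
\begin{equation}\label{cross}
|K_\psi\phi-K_\phi\psi|\leq C\big((\tau-\psi)\,e_\phi+(\phi-\tau)\,e_\psi\big).
\end{equation}

\emph{Step 3: the boost.} Let $\cJ=(\tau-\psi)K_\phi+(\phi-\tau)K_\psi$. Then
\[
\dv\cJ=(\tau-\psi)\dv K_\phi+(\phi-\tau)\dv K_\psi+K_\psi\phi-K_\phi\psi ,
\]
and \eqref{Kphi}, \eqref{cross} give $|\dv\cJ|\leq C\,\cJ t+Cr|Lw|^2$ in $\Omega$. On the faces of the wedge,
\[
\cJ\phi=\tfrac12r|\cT_\phi w|^2\ \text{ on }\{\phi=\tau\},\qquad \cJ\psi=\tfrac12r|\cT_\psi w|^2\ \text{ on }\{\psi=\tau\},\qquad \cJ\psi\geq0\ \text{ on }\{\psi=\tau_0\}.
\]
The wedge meets $\Sigma$ only along its edge. The divergence theorem for $e^{\sigma t}\cJ$ therefore reads
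\[
\int_{\phi=\tau}e^{\sigma t}\cJ\phi-\int_{\psi=\tau}e^{\sigma t}\cJ\psi+\int_{\psi=\tau_0}e^{\sigma t}\cJ\psi+\int_\Omega e^{\sigma t}(\sigma\,\cJ t+\dv\cJ)=0 .
\]
Choosing $\sigma\geq C$ yields \eqref{wedgeest}.
\end{proof}

\section{Choice of the contact point}

We argue by contradiction and suppose, until Section 6.3, that $S\cap\cD_\Gamma\neq\emptyset$. Then $m(y_0)>0$ for some $y_0\in\Gamma$.

We use the following fact of Lorentzian geometry \cite[Theorem 10.51]{ON}. A causal curve from a spacelike submanifold $H$ to a point can be deformed, by an arbitrarily small variation, into a timelike curve from $H$ to that point, unless it is a ray normal to $H$ with no focal point of $H$ before its end.

\begin{prop}\label{contact}
There are a point $p_1=(t_1,y_1)\in(0,T)\times\Gamma$, a closed ball $D\subset\Gamma$ centered at $y_1$, a function $h\in C^\infty(D)$, and a ray $\gamma$ from $p_1$ to a point $p_0=(t_0,x_0)\in S$, possibly with $p_0=p_1$, such that:
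\begin{enumerate}
\item[(i)] $h(y_1)=m(y_1)=t_1$, $h>m$ on $D\setminus\{y_1\}$, and $H=\{t=h(y),\ y\in D\}$ is spacelike;
\item[(ii)] every curve from $\{t\geq h(y),\ y\in D\}$ to $\hS$ that is causal for $\rho_1$ or $\rho_2$ is an initial part of $\gamma$;
\item[(iii)] for $j=1,2$, there is a phase $\phi_j$ of $L_j$ in a neighborhood of $\gamma$ that equals $t-h(y)$ on $\Sigma$ near $p_1$, and whose ray issued from $p_1$ enters $Q$ and contains $\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
We regard $\Sigma$ as a Lorentzian manifold. By Lemma \ref{l1}(b), no causal curve lying in $\Sigma$ joins two distinct points of the graph of $m$ in $\{t>0\}$. Let $p_\epsilon=(m(y_0)-\epsilon,y_0)$. The points of the graph that are reached from $p_\epsilon$ by causal curves in $\Sigma$ form a compact set. It shrinks to $(m(y_0),y_0)$ as $\epsilon\to0$. So, for small $\epsilon>0$, this set and the curves that reach it lie in a convex normal neighborhood contained in $(0,T)\times\Gamma$.

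On this set, the Lorentzian distance in $\Sigma$ from $p_\epsilon$ attains a positive maximum at some point $p_1=(t_1,y_1)$. The level set of the distance through $p_1$ is a smooth spacelike graph $H_0=\{t=h_0(y)\}$, with $h_0\geq m$ near $y_1$ and $h_0(y_1)=m(y_1)$. In local coordinates on $\pd M$ put $h=h_0+|y-y_1|^2$. This gives (i) for a small ball $D$.

A curve as in (ii) must start at $p_1$, and it can be prolonged until it ends in $S$. By Lemma \ref{l1}(b), if it is not a point, it is a ray transversal to $\Sigma$ at $p_1$. Small variations of an initial part of it, starting on $H_0$, stay in $Q$. By the same lemma none of them is timelike. Hence the ray is normal to $H_0$, and $H_0$ has no focal point on it before its end. There is exactly one future null direction at $p_1$ that is normal to $H_0$ and points into $Q$. So all these curves lie on one ray. Let $\gamma$ be the longest of them that ends in $S$. This proves (ii).

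If $p_0=p_1$, then (iii) is the local solvability of the eikonal equation. Otherwise it suffices to show that $H$ has no focal point on $\gamma$, the end $p_0$ included. Fix $p\in\gamma\setminus\{p_1\}$, and consider normal vector fields $Y$ along $\gamma$, taken modulo $\dot\gamma$, with $Y(p)=0$. Since $H_0$ has no focal point before $p$, its index form $I_0$ is nonnegative on such fields. The index form of $H$ is $I(Y)=I_0(Y)+\Theta(Y(p_1))$, where the quadratic form $\Theta$ comes from the term $|y-y_1|^2$ and is positive definite. If $Y$ is an $H$-Jacobi field with $Y(p)=0$, then $I(Y)=0$, so $Y(p_1)=0$. The boundary condition at $H$ then gives $Y'(p_1)=0$, and thus $Y=0$.

The method of characteristics now produces $\phi_1$. The two metrics agree to infinite order along $\gamma$, so they have the same Jacobi fields along it, and the same argument produces $\phi_2$.
\end{proof}

Every point $p\in Q$ near $p_0$ is reached, inside $Q$, by a ray that starts at a point of $\Sigma$ near $p_1$ where $t-h=\phi_1(p)$. Hence (ii) implies that, near $p_0$,
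\begin{equation}\label{side}
\hS\subset\{\phi_1\leq0\},\qquad \hS\cap\{\phi_1=0\}\subset\gamma .
\end{equation}
In particular, a smooth function supported in $\hS$ vanishes to infinite order at $p_0$.

We will also need nearby directions. Let $\xi$ be a null covector at $p_0$ close to $\xi_0=d\phi_1(p_0)$. The ray through $p_0$ with tangent $\xi^\sharp$ meets $\Sigma$ near $p_1$. Add to $h$ the small affine function that makes its graph pass through this point and be orthogonal to the ray there, and call the result $h^\xi$. Let $\phi_j^\xi$ be the corresponding phases. They depend smoothly on $\xi$ and equal $\phi_j$ for $\xi=\xi_0$. Moreover $\phi_1^\xi(p_0)=0$, and $d\phi_1^\xi(p_0)$ is proportional to $\xi$.

\section{Progressing wave solutions}

We say that we are in the \emph{reflecting case} if $p_0\in\Sigma$ and $p_0\neq p_1$. Then $x_0\neq y_1$, because $\gamma$ lies on a graph, and $\gamma$ leaves $Q$ transversally at $p_0$. In this case we use only $\xi=\xi_0$. We let $\psi_j$ be the phase of $L_j$ near $p_0$ such that $\psi_j=\phi_j$ and $\pd_\nu\psi_j=-\pd_\nu\phi_j$ on $\Sigma$. Then $\psi_j<\phi_j$ in the interior.

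In the next statement we omit the superscript $\xi$. Transport operators with phase $\phi_j$ or $\psi_j$ are those of $L_j$.

\begin{prop}\label{waves}
There are a neighborhood $N$ of $p_0$ in $Q$ and a bounded open interval $I$, containing the values of all the phases on $\overline N$, with the following property. For $\xi$ close to $\xi_0$ and $\tau\in I$ there is $f_\tau\in H^1(\Sigma)$, with compact support in $(0,T)\times\Gamma$, such that the solutions $U_j(\cdot,\tau)$ of \eqref{ibvp} for $L_j$ and $f_\tau$ satisfy, on $N$,
\[
U_j=\begin{cases}U_j^+\,\mathbf 1_{\{\phi_j>\tau\}}-U_j^-\,\mathbf 1_{\{\psi_j>\tau\}}&\text{in the reflecting case},\\ U_j^+\,\mathbf 1_{\{\phi_j>\tau\}}&\text{otherwise}.\end{cases}
\]
Here $U_j^\pm\in C^\infty(\overline N\times I)$ and
\[
U_j^+=(\phi_j-\tau)A_j+O\big((\phi_j-\tau)^2\big),\qquad U_j^-=(\psi_j-\tau)B_j+O\big((\psi_j-\tau)^2\big).
\]
The functions $A_j,B_j$ are smooth, positive and independent of $\tau$, and $\cT_{\phi_j}A_j=\cT_{\psi_j}B_j=0$. The functions $L_jU_j^\pm$ vanish to infinite order on the corresponding fronts. In the reflecting case, $A_j=B_j$ on $\Sigma$, and $U_j^+=U_j^-$ on $\Sigma$ for all $\tau\in I$.
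\end{prop}

\begin{proof}
Let $\chi\in C_0^\infty(D)$ equal $1$ near $y_1$, and let $\eta>0$ be small. Take
\[
f_\tau=\chi(y)\,(t-h(y)-\tau)_+\qquad\text{for }t\leq t_0+\eta,
\]
and cut it off smoothly before $t=T$. We drop the index $j$ and work in $\{t\leq t_0+\eta\}$. We take $\operatorname{supp}\chi$, $I$ and $|\xi-\xi_0|$ so small that the rays of $\phi$ issued from $\operatorname{supp}\chi$, at times near $t_1$, stay in the domain of $\phi$. By transversality we may also assume that they meet $\Sigma$ again only in the reflecting case, and then only once, near $p_0$.

Solve the transport equations
\[
\cT_\phi A^{(0)}=0,\qquad \cT_\phi A^{(k)}=-LA^{(k-1)}\quad(k\geq1),
\]
with $A^{(0)}=\chi$ and $A^{(k)}=0$ on $\Sigma$ near $p_1$. In the reflecting case, solve the same equations for $\psi$, with $B^{(k)}=A^{(k)}$ on $\Sigma$ near $p_0$. Let $\chi_0$ be a cutoff that equals $1$ near $0$ and has small support. Choose $\lambda_k\geq1$ growing so fast that
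\[
\mathbf A(p,s)=\sum_{k\geq0}A^{(k)}(p)\,\chi_0(\lambda_ks)\frac{s^{k+1}}{(k+1)!},\qquad \mathbf B(p,s)=\sum_{k\geq0}B^{(k)}(p)\,\chi_0(\lambda_ks)\frac{s^{k+1}}{(k+1)!}
\]
converge in $C^\infty$. Put
\[
U^{\rm app}=\mathbf A(p,\phi-\tau)\,\mathbf 1_{\{\phi>\tau\}}-\mathbf B(p,\psi-\tau)\,\mathbf 1_{\{\psi>\tau\}},
\]
where the second term is present only in the reflecting case, and extend it by zero. By \eqref{prod}, the functions $LU^{\rm app}$ and $U^{\rm app}_{|\Sigma}-f_\tau$ are smooth in $(p,\tau)$. They vanish near $t=0$. Hence $R=U-U^{\rm app}$ is smooth in $(p,\tau)$. In the reflecting case, $\mathbf A=\mathbf B$ and $R=0$ on $\Sigma$ near $p_0$.

It remains to show that $U(p,\tau)=0$ when $\phi(p)<\tau$ and $(p,\tau,\xi)$ is close to $(p_0,0,\xi_0)$. Consider causal curves from $\operatorname{supp}f_\tau$ to $p$, as $(p,\tau,\xi)\to(p_0,0,\xi_0)$. By the Arzel\`a--Ascoli theorem and Proposition \ref{contact}(ii), they converge to $\gamma$. So they eventually lie in the domain of $\phi$. Since $\phi\geq\tau$ at their initial points, we get $\phi(p)\geq\tau$, and the assertion follows from finite speed of propagation.

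Thus $R=0$ for $\phi\leq\tau$ near $p_0$. We take $U^+=\mathbf A(p,\phi-\tau)+R$ and $U^-=\mathbf B(p,\psi-\tau)$. Finally we shrink $N$, and the range of $\xi$, so that the phases take their values in $I$ and the rays through $\overline N$ start where $\chi=1$.
\end{proof}

Let $p\in N\setminus\hS$ be an interior point. By Lemma \ref{l1}(a), the functions $\tau\mapsto U_j(p,\tau)$ coincide. Their derivatives jump exactly at $\tau=\phi_j(p)$ and, in the reflecting case, at $\tau=\psi_j(p)<\phi_j(p)$. The sizes of the jumps are $A_j(p)$ and $B_j(p)$. By continuity up to the boundary,
\begin{equation}\label{match}
\phi_1=\phi_2,\qquad \psi_1=\psi_2,\qquad A_1=A_2,\qquad B_1=B_2\qquad\text{in }N\setminus\hS .
\end{equation}

\section{Uniqueness result}

We show that $L_1=L_2$ near $p_0$, which contradicts $p_0\in S$. The neighborhood $N$ will be shrunk without further notice.

\subsection{Contact away from the reflecting boundary}
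Suppose that $p_0\notin\Sigma$ or $p_0=p_1$. Hypothesis (H2) is not needed here.

\emph{Step 1: solutions as coordinates.} Take $\xi=\xi_0$ and a small delay $\tau<0$, and call the resulting solutions $e_j$. They are smooth and positive near $p_0$. Since $n\geq2$, we can choose $n+1$ linearly independent null covectors close to $\xi_0$. Let $u_j^0,\dots,u_j^n$ be the corresponding solutions, with a common delay $\tau'<0$. As $\tau'\to0$, the values $u_1^\alpha(p_0)$ tend to $0$, and the differentials $du_1^\alpha(p_0)$ tend to nonzero multiples of the chosen covectors. Fix $\tau'$ so close to $0$ that
\[
F_j=(u_j^0/e_j,\dots,u_j^n/e_j)
\]
has an invertible differential at $p_0$ for $j=1$.

By Lemma \ref{l1}(a), $F_1=F_2$ outside $\hS$, hence to infinite order at $p_0$. If $p_0=p_1$, then also $F_1=F_2$ and $e_1=e_2$ on $\Sigma$. So $\Phi=F_2^{-1}\circ F_1$ is a diffeomorphism between neighborhoods of $p_0$ in $Q$. It is the identity outside $\hS$, and on $\Sigma$ if $p_0=p_1$. Define
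\[
P_1u=e_1^{-1}L_1(e_1u),\qquad P_2u=\lambda\,\big[e_2^{-1}L_2\big(e_2\,(u\circ\Phi^{-1})\big)\big]\circ\Phi ,
\]
where the function $\lambda>0$ is chosen so that the coefficient of $\pd_t^2$ in $P_2$ is $\rho_1$. Both operators annihilate the constants and the components of $F_1$. Hence, in the coordinates $z=F_1$,
\[
P_1-P_2=\sum_{\alpha,\beta}\mathsf h^{\alpha\beta}\,\pd_{z^\alpha}\pd_{z^\beta},
\]
with no lower order terms. The symmetric tensor $\mathsf h$ is supported in $\hS$ and satisfies $\mathsf h(dt,dt)=0$.

\emph{Step 2: $\mathsf h$ vanishes near $p_0$.} Fix $\xi$ close to $\xi_0$, and put
\[
\phi=\phi_1^\xi,\qquad \tilde\phi=\phi_2^\xi\circ\Phi,\qquad \delta=\phi-\tilde\phi,\qquad V_1=U_1^+/e_1,\qquad V_2=(U_2^+/e_2)\circ\Phi,\qquad w=V_1-V_2 .
\]
We consider $w$ on $\{\phi\geq\tau\}$. By Lemma \ref{l1}(a) and \eqref{match}, $\delta$ and $w$ vanish outside $\hS$. If $p_0=p_1$, they also vanish on $\Sigma$.

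We have $P_1V_1=0$ for $\tau\leq\phi$ and $P_2V_2=0$ for $\tau\leq\tilde\phi$. Since $V_2$ is smooth in $(p,\tau)$, it follows that $|P_2V_2|\leq C|\delta|$ for $\tau\leq\phi$. Therefore
\begin{equation}\label{intsrc}
|P_1w|\leq C\big(|\mathsf h|+|\delta|\big)\qquad\text{on }\{\phi\geq\tau\}.
\end{equation}
On the front $\{\phi=\tau\}$ we have $w=-V_2=b\,\delta$, where $b$ is a smooth positive function of $p$. The eikonal equation for $\tilde\phi$ gives $\mathsf h(d\tilde\phi,d\tilde\phi)=\ip{d\tilde\phi}{d\tilde\phi}$. The right side is $O(|\pi_\phi d\delta|)$, because $d\tilde\phi+\pi_\phi d\delta$ is a multiple of the null covector $d\phi$. Hence
\begin{equation}\label{inttr}
|\mathsf h(d\tilde\phi,d\tilde\phi)|+|\delta|\leq C\big(|\pi_\phi dw|+|w|\big)\qquad\text{on }\{\phi=\tau\}.
\end{equation}

A quadratic form that vanishes on an open piece of the null cone is a multiple of $\ip\cdot\cdot$. Also $\ip{dt}{dt}\neq0$, and $d\tilde\phi(p_0)$ is proportional to $\xi$. So there is a finite set $\Xi$ of directions such that
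\begin{equation}\label{span}
|\mathsf h|^2\leq C\sum_{\xi\in\Xi}|\mathsf h(d\tilde\phi,d\tilde\phi)|^2\qquad\text{in }N .
\end{equation}

Let $\theta=\phi_1^{\xi_0}+\epsilon(t-t_0)$ and $E=\hS\cap\overline N\cap\{\theta\geq-\epsilon^2\}$. By \eqref{side}, on $E$ we have $t\geq t_0-\epsilon$ and $-\epsilon^2-\epsilon T\leq\phi_1^{\xi_0}\leq0$. Again by \eqref{side}, $E$ shrinks to $p_0$ as $\epsilon\to0$. Fix $\epsilon>0$ such that $E\subset N$.

Apply Proposition \ref{one} to $P_1$ and $w$, with this $\theta$ and $\theta_0=-\epsilon^2$. Insert \eqref{intsrc} and \eqref{inttr}, integrate over $\tau$ in the range of $\phi$, and sum over $\Xi$. With \eqref{span} we find
\[
\int_Ee^{\sigma\theta}\Big(|\mathsf h|^2+\sum_{\xi\in\Xi}\delta^2\Big)\leq\frac C\sigma\int_Ee^{\sigma\theta}\Big(|\mathsf h|^2+\sum_{\xi\in\Xi}\delta^2\Big).
\]
Taking $\sigma$ large gives $\mathsf h=0$ in $N\cap\{\theta>-\epsilon^2\}$. Thus $P_1=P_2$ near $p_0$.

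\emph{Step 3: the change of variables is trivial.} We now know that $\Phi$ is conformal from $\rho_1^{-1}dt^2-g$ to $\rho_2^{-1}dt^2-g$. The slices $\{t=s\}$ are totally geodesic for both metrics, and total umbilicity is conformally invariant. So $\Phi^{-1}(\{t=s\})$ is totally umbilic for the first metric.

For $s$ near $t_0$, write this hypersurface as a graph $t=s+\omega(x)$ over a fixed small connected neighborhood $O$ of $x_0$ in $M$. Umbilicity means that
\[
\nabla^2\omega=\mu\,g+\mathsf b\,\nabla\omega ,
\]
with a smooth function $\mu$ and a smooth tensor $\mathsf b$. Compare the divergence of this equation with the gradient of its trace, using $\dv\nabla^2\omega=\nabla\Delta_g\omega+\operatorname{Ric}\nabla\omega$. The result is $(n-1)|\nabla\mu|\leq C(|\nabla\omega|+|\mu|)$. By Gronwall's lemma along curves, $(\omega,\nabla\omega,\mu)$ vanishes in $O$ if it vanishes at one point.

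Such a point exists. If $p_0\notin\Sigma$, choose $x\in O$ with $\phi_1(t_0,x)>0$. By \eqref{side}, $\Phi$ is the identity near $(s,x)$ for $s$ close to $t_0$. If $p_0=p_1$, take $x=x_0$. Then $\omega=0$ on $\pd M$. Also $\pd_\nu\omega=0$ there, since the slices are orthogonal to $\Sigma$ and $\Phi$ is conformal. Differentiating $\nabla\omega=0$ along $\pd M$ gives $\mu=0$ on $\pd M$.

Thus $\Phi$ preserves $t$ near $p_0$. Being conformal, it also preserves the direction $\pd_t$ normal to the slices, so $\Phi(t,x)=(t,\Phi'(x))$. For $t$ slightly larger than $t_0$, $\Phi$ is the identity near $(t,x_0)$, by \eqref{side}. Hence $\Phi$ is the identity near $p_0$, and
\[
e_1^{-1}L_1(e_1\,\cdot)=\lambda\,e_2^{-1}L_2(e_2\,\cdot).
\]
The second order terms in $x$ give $\lambda=1$, and the first order terms in $x$ give $\nabla(e_1/e_2)=0$. At the point $(s,x)$ chosen above we have $e_1=e_2$. So $e_1=e_2$ and $L_1=L_2$ near $p_0$.

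\subsection{Contact on the reflecting boundary}
Suppose now that we are in the reflecting case. By (H2), there are $k\in\{0,1,2\}$ and a smooth function $c$ such that
\[
L_1-L_2=c\,\pd_t^{2-k}\qquad\text{in }N .
\]
Put
\[
\phi=\phi_1,\qquad \psi=\psi_1,\qquad r=\phi-\psi,\qquad \delta=\phi_1-\phi_2,\qquad \delta'=\psi_1-\psi_2 .
\]
The hypotheses of Theorem \ref{wedge} hold for $L_1$, with $A=A_1$ and $B=B_1$. For $\epsilon>0$ let
\[
N_\epsilon=N\cap\{\psi\geq-\epsilon\},\qquad E=N_\epsilon\cap\hS .
\]
By \eqref{side}, $-\epsilon\leq\psi\leq\phi\leq0$ on $E$. Near $p_0$, the only point of $\hS$ with $\psi=\phi=0$ is $p_0$. So $E$ is compact for small $\epsilon$, and it shrinks to $p_0$ as $\epsilon\to0$. Define
\[
\fn=\norm{\rho_1-\rho_2}_{C^2(N_\epsilon)}+\norm\delta_{C^2(N_\epsilon)}+\norm{\delta'}_{C^2(N_\epsilon)} .
\]
By \eqref{match}, these three functions are supported in $\hS$. Hence they vanish to infinite order at $p_0$, and $\fn\to0$ as $\epsilon\to0$. All constants below are independent of $\epsilon$, and all $L^2$ and $C^l$ norms are taken over $N_\epsilon$.

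\emph{Step 1: the mismatch of the fronts.} We claim that, for each fixed $C_0$ and all sufficiently small $\epsilon$,
\begin{equation}\label{boot}
\norm{r(\rho_1-\rho_2)}_{L^2}\leq C_0\,\fn^2\quad\Longrightarrow\quad\fn=0 .
\end{equation}
Take $\psi$, $r$ and $n-1$ further functions as coordinates. Then $N_\epsilon$ is a piece of a translate of the quarter-space $[0,\infty)^2\times\R^{n-1}$. Let $v$ be a fixed smooth function on $N$ supported in $\hS$. Its restriction to $N_\epsilon$ extends by zero to the quarter-space, with all derivatives bounded uniformly in $\epsilon$. The Gagliardo--Nirenberg inequality therefore gives
\[
\norm v_{C^3}\leq C\norm v_{L^2}^{3/4},
\]
where $C$ depends on a higher norm of $v$. Also $\norm v_{C^2}\leq C\norm{rv}_{C^3}$, by Taylor's formula in $r$. Under the hypothesis of \eqref{boot} we obtain $\norm{\rho_1-\rho_2}_{C^2}\leq C\fn^{3/2}$.

Subtracting the eikonal equations gives
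\begin{equation}\label{eik}
2Z_\phi\delta=-(\rho_1-\rho_2)(\pd_t\phi_2)^2+\ip{d\delta}{d\delta},\qquad 2Z_\psi\delta'=-(\rho_1-\rho_2)(\pd_t\psi_2)^2+\ip{d\delta'}{d\delta'} .
\end{equation}
Both right sides are $O(\fn^{3/2})$. The function $\psi$ does not decrease along the forward integral curves of $Z_\phi$ and $Z_\psi$. Those of $Z_\psi$ move into the interior and leave $E$, where $\delta'$ becomes zero. Those of $Z_\phi$ either leave $E$ or reach $\Sigma$, where $\delta=\delta'$. Integration along these curves gives $|\delta'|+|\delta|\leq C\fn^{3/2}$ in $N_\epsilon$. Interpolating once more, we get $\fn\leq C\fn^{9/8}$. Since $\fn\to0$ as $\epsilon\to0$, this proves \eqref{boot}.

In particular, if $k\geq1$, then $\rho_1=\rho_2$ in $N$ and $\fn=0$. If $k=2$, the two operators also have the same transport equations in $N_\epsilon$. Following the same integral curves and using \eqref{match}, we then get $B_1=B_2$ and $A_1=A_2$ in $N_\epsilon$.

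\emph{Step 2: the equations between and behind the fronts.} For $-\epsilon<\tau<0$ put
\[
w^\pm=\pd_\tau^k(U_1^\pm-U_2^\pm),\qquad w^0=w^+-w^- ,
\]
and
\[
\Omega_\tau=N_\epsilon\cap\{\psi\leq\tau\leq\phi\},\qquad \Omega^0_\tau=N\cap\{\psi\geq\tau\}.
\]
By Lemma \ref{l1}(a) and \eqref{match}, the restrictions of $w^+$ to $\Omega_\tau$ and of $w^0$ to $\Omega_\tau^0$ are supported in $E$. By Proposition \ref{waves}, $w^0=0$ on $\Sigma$. We claim that
\begin{equation}\label{src}
|L_1w^+|\leq C\big(|c|+\fn^2\big)\ \text{ in }\Omega_\tau,\qquad |L_1w^0|\leq C\big(r|c|+\fn^2\big)\ \text{ in }\Omega_\tau^0 .
\end{equation}

Indeed, in $\Omega_\tau$ we have
\[
L_1(U_1^+-U_2^+)=-c\,\pd_t^{2-k}U_2^+-L_2U_2^+ .
\]
The last term vanishes for $\psi_2\leq\tau\leq\phi_2$. If $k\geq1$, this covers $\Omega_\tau$, and we differentiate the identity $k$ times in $\tau$. If $k=0$, then $\tau$ is within distance $\fn$ of that interval. At interior points the interval has positive length, so Taylor's formula in $\tau$ gives $L_2U_2^+=O(\fn^2)$.

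The argument in $\Omega^0_\tau$ is the same, with $U_j^+-U_j^-$ in place of $U_j^+$. The extra factor $r$ appears because $U_2^+-U_2^-$ vanishes on $\Sigma$ for all $\tau$, and so do its derivatives in $t$ and $\tau$. This proves \eqref{src}.

\emph{Step 3: the traces on the fronts.} Let
\[
\alpha=A_2(\pd_t\phi_2)^{2-k},\qquad \beta=B_2(\pd_t\psi_2)^{2-k}.
\]
These functions are smooth, positive, and equal on $\Sigma$. With the transport operators of $L_1$, we claim that in $N_\epsilon$
\begin{equation}\label{tr}
\cT_\phi w^+=(-1)^{k+1}c\,\alpha+O(\fn^2)\ \text{ on }\{\phi=\tau\},\qquad \cT_\psi w^-=(-1)^{k+1}c\,\beta+O(\fn^2)\ \text{ on }\{\psi=\tau\}.
\end{equation}
We prove the first formula. The second is proved in the same way. Recall that $\cT_\phi$ differentiates only along the front.

If $k=0$, then on the front $w^+=-U_2^+=\delta A_2+\delta^2b$, where $b$ is a smooth function of $p$. The coefficients of $\cT_\phi$ differ by $O(\fn)$ from those of the transport operator of $L_2$ and $\phi_2$, so $\cT_\phi A_2=O(\fn)$. Hence $\cT_\phi w^+=2A_2Z_\phi\delta+O(\fn^2)$, and \eqref{eik} gives the claim.

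If $k=1$, then on the front $w^+=A_2-A_1$. The two transport operators differ by $c\,\pd_t\phi$, so $\cT_\phi w^+=c\,\pd_t\phi\,A_2$.

If $k=2$, then $A_1=A_2$, and $U_1^+-U_2^+=\frac12(\phi-\tau)^2b$ with $b$ smooth in $(p,\tau)$. On the front $w^+=b$. The identity $L_1(U_1^+-U_2^+)=-cU_2^+$ holds to infinite order there. Its terms of first order in $\phi-\tau$ give, by \eqref{prod}, $\cT_\phi b=-cA_2$.

\emph{Step 4: the first moment in the delay.} Apply Proposition \ref{one} to $w^0$, with the phase $\psi$, the weight $\theta=t$, $\theta_0=0$, and a fixed large parameter. By \eqref{src},
\begin{equation}\label{w0}
\int_{\psi=\tau}|\cT_\psi w^0|^2\leq C\int_E\big(r^2c^2+\fn^4\big).
\end{equation}
Now we use \eqref{tr}, the relation $w^+=w^-+w^0$, and the bound $\beta^2\leq\alpha^2+Cr$. In every cross term we attach the factor $r$ to $c$. This gives
\begin{align*}
r\alpha^2c^2&\leq r|\cT_\phi w^+|^2+C\big(r^2c^2+\fn^4\big)&&\text{on }\{\phi=\tau\},\\
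r|\cT_\psi w^+|^2&\leq r\alpha^2c^2+C\big(r^2c^2+\fn^4+|\cT_\psi w^0|^2\big)&&\text{on }\{\psi=\tau\}.
\end{align*}
Apply Theorem \ref{wedge} to $w^+$ with $\tau_0=-\epsilon$, and insert these inequalities together with \eqref{src} and \eqref{w0}. With all integrals restricted to $E$, we obtain
\begin{multline*}
\int_{\phi=\tau}e^{\sigma t}r\alpha^2c^2-\int_{\psi=\tau}e^{\sigma t}r\alpha^2c^2\\
\leq C\int_{\phi=\tau}\big(r^2c^2+\fn^4\big)+C\int_{\psi=\tau}\big(r^2c^2+\fn^4\big)+C\int_E\big(r^2c^2+\fn^4\big)+C\int_{\Omega_\tau}r\,c^2 .
\end{multline*}
Multiply by $\tau+\epsilon$, which lies between $0$ and $\epsilon$, and integrate over $-\epsilon<\tau<0$. The left side becomes
\[
\int_E\big((\phi+\epsilon)-(\psi+\epsilon)\big)\,e^{\sigma t}r\alpha^2c^2=\int_Ee^{\sigma t}\alpha^2r^2c^2 .
\]
On the right side, note that a given point lies in $\Omega_\tau$ only for $\tau$ in an interval of length $r$. Hence
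\[
\norm{rc}_{L^2}^2\leq C\epsilon\,\big(\norm{rc}_{L^2}^2+\fn^4\big).
\]
For small $\epsilon$ it follows that $\norm{rc}_{L^2}\leq\fn^2$.

If $k\geq1$, we already know that $\fn=0$. If $k=0$, then $c=\rho_1-\rho_2$, and \eqref{boot} gives $\fn=0$. In all cases $c=0$ in $N_\epsilon$, which is a neighborhood of $p_0$. Thus $L_1=L_2$ near $p_0$.

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{t1}]
Sections 6.1 and 6.2 show that the assumption $S\cap\cD_\Gamma\neq\emptyset$ leads to a contradiction. So $\cF_1=\cF_2$ implies \eqref{concl}. Conversely, assume \eqref{concl}. The solution $u_1$ of \eqref{ibvp} for $L_1$ is supported in $\cD_\Gamma$, so it also solves $L_2u_1=0$. Hence $u_1=u_2$ and $\cF_1=\cF_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
(i) We use the global form of Tataru's theorem, see \cite{Ta} and \cite[Section 6]{LL}. It concerns a wave operator with smooth time-independent coefficients, lower order terms included. Suppose that a solution on a time interval has zero Dirichlet data on $\pd M$ and zero Neumann data on $\Gamma'$. If the length of the interval exceeds twice the largest travel time from a point of $M$ to $\Gamma'$, then the solution is zero.

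This applies to $u_1-u_2$ on $[T-T_0,T]$, because $\Lambda_1=\Lambda_2$. Hence $\cF_1=\cF_2$, and Theorem \ref{t1} gives \eqref{concl}.

(ii) Let $F\in C_0^\infty((0,T)\times\Gamma')$. Let $w_j$ solve $L_jw_j=0$, with $w_j=F$ on $\Sigma$ and zero Cauchy data at $t=T$. Then $v_j=\pd_t^2w_j$ solves the adjoint equation $\pd_t^2(\rho_jv_j)-\Delta_gv_j=0$. For $f\in C_0^\infty((0,T)\times\Gamma)$, Green's formula gives
\[
\int_\Sigma(\Lambda_jf)\,\pd_t^2F=\int_\Sigma f\,\pd_t^2\pd_\nu w_j .
\]
Thus $\pd_t^2\pd_\nu(w_1-w_2)=0$ on $(0,T)\times\Gamma$. Both $w_j$ vanish near $t=T$, so $\pd_\nu w_1=\pd_\nu w_2$ on $(0,T)\times\Gamma$.

After the change of variable $t\mapsto T-t$, this is the hypothesis of part (i) with $\Gamma$ and $\Gamma'$ exchanged. Condition (H2) holds because $a_j=q_j=0$. The conclusion follows from (i).
\end{proof}

\end{document}
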